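\documentclass[12pt]{amsart}
\title[Contractible 3-manifolds and scalar curvature]{Complete contractible 3-manifolds of nonnegative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53C21; Secondary: 57K30, 53A10}
\keywords{open 3-manifold, Whitehead manifold, scalar curvature, quasi-exhaustion, least area disk}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newcommand{\RR}{\ensuremath{\mathbf{R}^2}}
\newcommand{\RRR}{\ensuremath{\mathbf{R}^3}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bd}{\partial}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\begin{abstract}
A contractible open 3-manifold need not be homeomorphic to \RRR. We show that it must be if it carries a complete Riemannian metric of nonnegative scalar curvature. More generally, an orientable open 3-manifold with first Betti number zero carries such a metric if and only if it is a locally finite connected sum of spherical space forms. Neither bounded geometry nor a rate of decay for the curvature is assumed. We also show that every complete orientable 3-manifold of nonnegative scalar curvature is exhausted by compact submanifolds bounded by spheres and tori.
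\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an open 3-manifold, and consider whether it carries a complete metric whose scalar curvature $R$ is positive. (All 3-manifolds here are smooth and orientable, and $M$ is always connected and without boundary.) Examples are not scarce. Paraboloids give such metrics on \RRR\ and on $\RR\times S^1$. Call $M$ a \textbf{spherical sum} if it contains a locally finite family of disjoint 2-spheres such that cutting along them and capping with balls produces closed spherical space forms. We allow $S^3$ as a summand, so \RRR\ is a spherical sum. Joining the summands by long necks as in \cite{GL80} gives every spherical sum a complete metric with $R>0$.

Yau asked for the list of all examples \cite[Problem 27]{Yau}. The basic test case is that of a \textbf{Whitehead manifold}, a contractible open 3-manifold not homeomorphic to \RRR. There are uncountably many of these, and the fundamental group says nothing about them. We show that none of them is on the list.

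\begin{thm}
A contractible 3-manifold which has a complete metric with $R\geq 0$ is diffeomorphic to \RRR.
\end{thm}

This is a special case of a classification.

\begin{thm}
Let $M$ be an open 3-manifold with $H_1(M;\Q)=0$. The following are equivalent.
\begin{enumerate}
\item $M$ has a complete metric with $R\geq 0$.
\item $M$ has a complete metric with $R>0$.
\item $M$ is a spherical sum.
\end{enumerate}
\end{thm}

In particular the universal covering space of every complete 3-manifold with $R\geq0$ is a spherical sum of copies of $S^3$. The next two results need no hypothesis on homology.

\begin{thm}
If $M$ has a complete metric with $R\geq 0$, then every compact subset of $M$ lies in the interior of a compact, connected 3-dimensional submanifold whose boundary consists of spheres and tori.
\end{thm}

It follows that if $M$ is the interior of a compact manifold, then each boundary component has genus at most one. Thus an open handlebody of genus at least two has no complete metric with $R\geq0$, which answers a question of Gromov (see \cite{Gr}, \cite{CLX}).

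An irreducible open 3-manifold is \textbf{\RR-irreducible} if every properly embedded plane in it bounds a halfspace.

\begin{thm}
Suppose $M$ is open and irreducible and has a complete metric with $R>0$. Then either
\begin{enumerate}
\item $M$ is diffeomorphic to \RRR, or
\item $M$ is exhausted by solid tori, each having a meridian disk which meets the preceding one in a single meridian disk.
\end{enumerate}
In the second case $\pi_1(M)$ is infinite cyclic and $M$ is not \RR-irreducible.
\end{thm}

The strongest earlier results known to us make an additional assumption, either on the metric or on the topology. When $R$ has a positive lower bound, Theorem 1 goes back to Gromov and Lawson \cite{GL83} and to Chang, Weinberger, and Yu \cite{CWY}. Connected sum decompositions in that case are due to Bessi\`eres, Besson, and Maillot \cite{BBM} for bounded geometry, and to Gromov \cite{Gr} and Wang \cite{W3} in general. Balacheff, Gil Moreno de Mora Sard\`a, and Sabourau \cite{BGS} allow $R$ to decay quadratically, with a large constant. For arbitrary metrics Wang proved Theorem 1 when $M$ is an ascending union of solid tori \cite{W1} and when its fundamental group at infinity is trivial \cite{W2}. Chodosh, Lai, and Xu \cite{CLX} proved Theorem 1 and the statement about handlebodies assuming bounded geometry; they used inverse mean curvature flow to find an exhaustion by spheres and tori. Yan and Zhu \cite{YZ} obtained these conclusions with harmonic functions, again under additional hypotheses on the metric.

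The topological part of our argument comes from Myers' construction of \RR-irreducible Whitehead manifolds \cite[section 3]{My}, which develops a criterion of Scott and Tucker \cite{ST}. Myers works with \textbf{quasi-exhaustions}, nested sequences $\{C_n\}$ of compact submanifolds which need not fill the manifold. If the boundaries are incompressible outside $C_n$ and the shells $C_{n+1}-\inte C_n$ have no essential annuli, then each essential disk in $C_{n+1}$ contains two disjoint essential subdisks at the level of $C_n$. This doubling is used there to exclude non-trivial planes. We show that in a counterexample to Theorem 2 a quasi-exhaustion with this doubling arises of its own accord. Disks then accumulate exponentially large area in $C_1$, which a stable minimal disk cannot do when $R>0$. The idea of opposing a count of subdisks to stability is due to Wang \cite{W1}.

The doubling depends on the absence of boundary components of higher genus, and this is supplied by Theorem 3. Its proof uses Stern's level set identity \cite{St}, in a logarithmic form related to those of \cite{MW} and \cite{AMO}, applied to the equation $\Delta G=f|\nabla G|$ of \cite{HKK}. We let $f$ grow with the distance, as in the band estimates of \cite{Gr} and \cite{HKKZ}. The point is that a weighted flux inequality then bounds all the errors created by $f$ in terms of data on one fixed surface. As in the shielding theorem of \cite{LUY}, the distant geometry becomes irrelevant.

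We do not answer Yau's question in full. The expected answer is the following.

\begin{conj}
A complete 3-manifold with $R>0$ is a locally finite connected sum of spherical space forms and copies of $S^2\times S^1$ and $\RR\times S^1$.
\end{conj}

Theorem 2 proves this when the first Betti number vanishes. For irreducible manifolds Theorem 4 leaves open only the case in which infinitely many of the solid tori are locally knotted in their successors.

Section 2 contains the level set estimate, and section 3 deduces Theorem 3. Section 4 constructs the quasi-exhaustions and establishes the doubling. Section 5 gives the opposing bound. Theorems 1 and 2 are proved in section 6 and Theorem 4 in section 7. We use the loop theorem, the sphere theorem, and Kneser's decomposition as they appear in \cite{He}, and Perelman's geometrization theorem \cite{MT}.

\section{Level surfaces of small genus}

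In this section $N$ is a compact, connected Riemannian 3-manifold whose boundary is the disjoint union of two non-empty closed surfaces $\bd_0$ and $\bd_1$, neither of which need be connected. Let $T>0$, and let $f$ be a smooth positive function on $N$ with
\begin{equation}\label{f}
|\nabla f|\leq \tfrac12 f^2,\qquad R\geq -f^2 .
\end{equation}
Let $G_0$ be the harmonic function equal to $1$ on $\bd_0$ and to $e^{-T}$ on $\bd_1$. It does not depend on $f$.

\begin{lem}
There is a function $G\in C^2(N)$ with the same boundary values as $G_0$ such that $\Delta G=f|\nabla G|$. It has the following properties.
\begin{enumerate}
\item $e^{-T}<G<1$ in $\inte N$, and $\nabla G\neq0$ on $\bd N$. If $G$ is constant on the boundary of a compact 3-dimensional submanifold, then it is constant on that submanifold.
\item $G$ is smooth where $\nabla G\neq 0$, and almost every value is regular.
\item $|\nabla G|\leq|\nabla G_0|$ on $\bd_1$.
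\item $\int_N f^2|\nabla G|\leq 2\int_{\bd_0}f|\nabla G|$.
\end{enumerate}
\end{lem}

\begin{proof}
We recall the existence argument (compare \cite{HKK}). For $0\leq\sigma\leq1$ a solution of $\Delta G=\sigma f|\nabla G|$ solves a linear equation with bounded first order coefficients and no term of order zero. So it obeys the strong maximum principle and the Hopf lemma. With bounded boundary values it is therefore bounded, and the $W^{2,p}$ estimate and interpolation bound it in $C^{1,\alpha}$. The Leray--Schauder theorem gives a solution for $\sigma=1$, and Schauder theory puts it in $C^{2,\alpha}(N)$ \cite{GT}. This also proves (1).

Smoothness off the critical set is elliptic regularity. Since $f|\nabla G|$ is Lipschitz, $G$ is locally in $W^{3,p}$ for all finite $p$. Sard's theorem holds for such functions of three variables when $p>3$ \cite{DP}. This proves (2).

Since $G$ is subharmonic we have $e^{-T}\leq G\leq G_0$, with equality on $\bd_1$. This gives (3). Finally,
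\[ \dv(f\nabla G)=f^2|\nabla G|+\langle\nabla f,\nabla G\rangle\geq\tfrac12f^2|\nabla G|. \]
The outward derivative of $G$ is $|\nabla G|$ on $\bd_0$ and is negative on $\bd_1$, so integration gives (4).
\end{proof}

Put $u=-\log G$ and $v=|\nabla u|$. Then $u=0$ on $\bd_0$, $u=T$ on $\bd_1$, and
\[ \Delta u=v^2-fv. \]
Let $\Sigma_t=u^{-1}(t)$. Where $v>0$ let $\nu=\nabla u/v$, and let $A$, $H$, and $\kappa$ be the second fundamental form, mean curvature, and Gauss curvature of the level surfaces. Our sign convention is $H=\dv\nu$.

\begin{lem}
If $\chi(\Sigma_t)\leq-2$ for almost every $t\in(0,T)$, then
\[ 4\pi T+\int_{\bd_1}\Bigl(v(H+f)-\frac{v^2}{2}\Bigr)\leq
\int_{\bd_0}\Bigl(v(H+f)-\frac{v^2}{2}\Bigr)+2\int_Nf^2v. \]
\end{lem}

\begin{proof}
We work first on the set where $v>0$. Write $u_{\nu\nu}=\nabla^2u(\nu,\nu)=\bd_\nu v$. We have
\begin{gather*}
vH=\Delta u-u_{\nu\nu},\qquad v^2|A|^2=|\nabla^2u|^2-2|\nabla v|^2+u_{\nu\nu}^2,\\
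2\Ric(\nu,\nu)=R-2\kappa+H^2-|A|^2 .
\end{gather*}
Substituting these in Bochner's formula gives Stern's identity
\[ v\Delta v=\tfrac12|\nabla^2u|^2+\tfrac12v^2(R-2\kappa)+\tfrac12(\Delta u)^2-u_{\nu\nu}\Delta u+\langle\nabla u,\nabla\Delta u\rangle. \]
By the equation for $u$ the last two terms add up to $v^2u_{\nu\nu}-v^2\bd_\nu f$. Let
\[ X=\tfrac12v\nabla u-\nabla v. \]
Then $\langle X,\nu\rangle=v(H+f)-\frac12v^2$, and $\dv X=vq$, where
\begin{equation}\label{q}
q=\kappa-\tfrac12R+\bd_\nu f+\tfrac12f(v-f)-\tfrac12u_{\nu\nu}-\frac{|\nabla^2u|^2}{2v^2}.
\end{equation}
Put $b=v-f$ and $s=u_{\nu\nu}/v$. Then
\[ |\nabla^2u|^2\geq u_{\nu\nu}^2+\tfrac12(\Delta u-u_{\nu\nu})^2=v^2\bigl(s^2+\tfrac12(b-s)^2\bigr). \]
So the last three terms of (\ref{q}) add up to at most
\[ \tfrac12fb-\tfrac14b^2-\tfrac12fs-\tfrac34s^2\leq\tfrac14f^2+\tfrac1{12}f^2. \]
With (\ref{f}) this yields
\begin{equation}\label{qk}
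q\leq\kappa+2f^2 .
\end{equation}

Next we integrate across the critical set. By the Gauss equation $\kappa-\frac12|A|^2$ is bounded above, and $|A|\leq|\nabla^2u|/v$. Since $u\in C^2(N)$, formula (\ref{q}) shows that $q$ is bounded above. Let $\zeta$ be a smooth function which is $0$ on $[0,\varepsilon]$ and $1$ on $[2\varepsilon,\infty)$, with $0\leq\zeta'\leq2/\varepsilon$. Then
\[ \dv(\zeta(v)X)=\zeta(v)vq+\zeta'(v)\bigl(\tfrac12v\langle\nabla v,\nabla u\rangle-|\nabla v|^2\bigr)\leq\zeta(v)vq+2\varepsilon^3, \]
because the expression in the large parentheses is at most $v^4/16$. For small $\varepsilon$ we have $\zeta(v)=1$ on $\bd N$. Apply the divergence theorem and let $\varepsilon\to0$. Fatou's lemma and the coarea formula give
\[ \int_{\bd_1}\langle X,\nu\rangle-\int_{\bd_0}\langle X,\nu\rangle\leq\int_{\{v>0\}}vq=\int_0^T\!\!\int_{\Sigma_t}q\;dt. \]
For almost every $t$, (\ref{qk}) and the Gauss--Bonnet theorem bound the inner integral by $-4\pi+2\int_{\Sigma_t}f^2$. Another use of the coarea formula finishes the proof.
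\end{proof}

For a closed surface $F$ with mean curvature $H$ in a Riemannian 3-manifold, define
\[ T(F)=\frac1{4\pi}\Bigl(2+\int_FH^2\Bigr),\qquad L(F)=40\,e^{T(F)}\sqrt{\area(F)}. \]
Discarding components of $F$ does not increase $L(F)$.

\begin{lem}
Let $L\geq L(\bd_0)$, and let $d$ be the distance from $\bd_0$ in $N$. Suppose that
\begin{enumerate}
\item $d\geq L$ on $\bd_1$,
\item $R\geq0$ wherever $d\leq L$, and
\item every 2-sphere in $\inte N$ bounds a compact submanifold of $\inte N$.
\end{enumerate}
Then $\inte N$ contains a finite union of disjoint tori which has odd intersection number with every arc from $\bd_0$ to $\bd_1$.
\end{lem}

\begin{proof}
Let $T=T(\bd_0)$. For $0<\eta<L/4$ the function $\max\{\eta,(L-d)/4\}$ is $\frac14$-Lipschitz. Approximate it within $\eta/2$ by a smooth function $w$ with $|\nabla w|\leq\frac12$, and let $f=1/w$. Then $|\nabla f|\leq\frac12f^2$. Also $f\leq8/L$ on $\bd_0$, while $f\geq2/(3\eta)$ wherever $d\geq L$. So we may choose $\eta$ so small that (\ref{f}) holds and
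\[ f\geq|H|+\tfrac12e^T|\nabla G_0|\quad\text{on }\bd_1. \]

Let $G$ be given by Lemma 2.1, and suppose that $\chi(\Sigma_t)\leq-2$ for every regular value $t$. By Lemma 2.1(3) the integral over $\bd_1$ in Lemma 2.2 is nonnegative. Since $v\leq e^T|\nabla G|$, with $v=|\nabla G|$ on $\bd_0$, Lemma 2.1(4) gives $\int_Nf^2v\leq2e^T\int_{\bd_0}fv$. Therefore
\begin{align*}
4\pi T&\leq\int_{\bd_0}\Bigl(v(H+f+4e^Tf)-\frac{v^2}2\Bigr)\leq\frac12\int_{\bd_0}\bigl(|H|+5e^Tf\bigr)^2\\
&\leq\int_{\bd_0}H^2+25e^{2T}\Bigl(\frac8L\Bigr)^2\area(\bd_0)\leq\int_{\bd_0}H^2+1.
\end{align*}
This contradicts the definition of $T$.

Hence some regular level $\Sigma_t$, which is a closed orientable surface, has $\chi(\Sigma_t)\geq0$. None of its components is a sphere, since otherwise hypothesis (3) and Lemma 2.1(1) would make $G$ constant on one side of it. So all of them are tori. Being a regular level, $\Sigma_t$ has the stated intersection numbers.
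\end{proof}

\section{The proof of Theorem 3}

Lemma 2.3 puts no condition on the metric far from $\bd_0$. We use this freedom to arrange its third hypothesis.

\begin{lem}
Let $Z$ be a compact, connected 3-dimensional submanifold of a simply connected 3-manifold, and let $S$ be a 2-sphere in $\bd Z$. By attaching 2-handles and 3-handles along $\bd Z-S$ one can obtain a rational homology ball with boundary $S$.
\end{lem}

\begin{proof}
By the Mayer--Vietoris sequence $H_1(\bd Z;\Q)\to H_1(Z;\Q)$ is onto. For any compact orientable 3-manifold the rank of this map is the total genus $g$ of the boundary. So $b_1(Z)=g$. If $g>0$, some simple closed curve in $\bd Z$ is non-zero in $H_1(Z;\Q)$, and attaching a 2-handle along it lowers both $b_1$ and $g$ by one. Repeat until both are zero, and cap all the boundary spheres other than $S$.
\end{proof}

\begin{proof}[Proof of Theorem 3]
We may assume that $M$ is open and that the given set is a compact, connected 3-dimensional submanifold $K$. Let $L=L(\bd K)$. By completeness there is a compact submanifold $\Omega$ whose interior contains the closed $L$-neighborhood of $K$. By Kneser's theorem we can delete from $\Omega-\inte K$ open product neighborhoods of finitely many disjoint spheres so that each remaining component $P$ becomes an irreducible manifold $\widehat P$ when its new boundary spheres are capped with balls.

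Let $P$ be a component which meets $\bd K$. Put $\bd_0=P\cap\bd K$ and $\bd_1=P\cap\bd\Omega$. We will find a compact submanifold $P'$ of $P$ whose boundary consists of $\bd_0$, spheres, and tori, and each of whose components meets $\bd_0$. The union of $K$ with all the $P'$ is then the desired submanifold. If $\bd_1=\emptyset$ we take $P'=P$. So assume $\bd_1\neq\emptyset$.

Lift each new boundary sphere $S$ of $P$ to the universal covering space of $M$. The lift separates. Let $Y_S$ be the closed side of it opposite to that on which $P$ locally lies. Choose a compact, connected submanifold $Z_S$ of $Y_S$ which is a neighborhood in $Y_S$ of the closed $L$-neighborhood of the lift. Enlarge $Z_S$ to a rational homology ball $B_S$ by Lemma 3.1, and extend the metric arbitrarily over the handles. Glue all the $B_S$ to $P$. The result is a smooth Riemannian manifold $N$ with boundary $\bd_0\cup\bd_1$.

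A path of length at most $L$ starting on $\bd_0$ stays in the union of $P$ and the $Z_S$, which maps to $M$ by a local isometry. Thus hypotheses (1) and (2) of Lemma 2.3 hold. Collapsing each $B_S$ to a ball gives a map $N\to\widehat P$ which is an isomorphism on rational homology, and $\pi_2(\widehat P)=0$ by the sphere theorem. So every sphere in $\inte N$ is rationally null-homologous. It therefore separates $N$, with all of $\bd N$ on one side. This is hypothesis (3).

Take the union of tori provided by Lemma 2.3. By surgeries along innermost disks in the spheres $S$, replace it by a surface $F$ disjoint from them. Then $F$ consists of spheres and tori, and its class mod 2 has not changed. Hence $F\cap P$ separates $\bd_0$ from $\bd_1$ in $P$. Let $P'$ be the closure of the union of those components of $P-F$ which meet $\bd_0$.
\end{proof}

Suppose $M$ has an end of the form $F\times[0,\infty)$, with $F$ a closed surface. By Theorem 3 some sphere or torus in this end projects to $F$ with non-zero degree. So $F$ has genus at most one, as claimed in the introduction.

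\section{Toral quasi-exhaustions and the doubling of disks}

Let $C_0$ be a compact, connected 3-dimensional submanifold of the open Riemannian 3-manifold $M$. A \textbf{toral quasi-exhaustion} at $C_0$ is a sequence $C_1,C_2,\ldots$ of such submanifolds, with $C_n\subseteq\inte C_{n+1}$ for $n\geq0$, such that
\begin{enumerate}
\item for $n\geq1$, $\bd C_n$ consists of spheres and at least one torus,
\item each of these tori is $\pi_1$-injective in $M-C_0$, and
\item each compact subset of $M$ misses the tori of $\bd C_n$ for all large $n$.
\end{enumerate}
The spheres are not required to go to infinity, so the union of the $C_n$ may be smaller than $M$. We call the sequence \textbf{unlinked} if, for $n\geq1$, every loop in $C_n$ is rationally null-homologous in the complement of the tori of $\bd C_{n+1}$. This condition will take the place of the absence of annuli in \cite{My}.

Let $C$ be a compact 3-dimensional submanifold, and let $D$ be an embedded disk transverse to $\bd C$ with $\bd D\cap C=\emptyset$. The curves of $D\cap\bd C$ cut $D$ into planar \textbf{pieces}. Each piece has one outer boundary curve and possibly some inner ones. The \textbf{root} is the piece containing $\bd D$. A curve in $\bd C$ is \textbf{essential} if it bounds no disk there.

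Suppose that $Q$ is the root, or a piece whose outer curve is essential. Its inessential inner curves bound disks in $\bd C$, which we may take to be pairwise disjoint or nested. Push these disks slightly to the side on which $Q$ lies, pushing the inner of two nested disks further, and use them to cap $Q$. This gives an embedded surface $\widehat Q$ which agrees with $Q$ outside a thin collar of $\bd C$.

\begin{lem}
Suppose that $M$ satisfies the conclusion of Theorem 3, that $H_1(M;\Q)=0$, and that $C_0$ does not lie in the interior of a compact submanifold bounded by spheres. Then there is an unlinked toral quasi-exhaustion at $C_0$.
\end{lem}

\begin{proof}
Given $C_n$, choose a compact set $J$ which contains the $(n+1)$-neighborhood of $C_n$ and in which every loop of $C_n$ is rationally null-homologous. Choose a compact, connected $C'$, bounded by spheres and tori, with $J\subseteq\inte C'$.

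We now compress, as in the end reductions of \cite{BT}. If $\bd C'$ has a compressing disk in $M-C_n$, add a neighborhood of it to $C'$ or remove one, according to the side on which it lies. This turns one torus into a sphere and keeps $C'$ connected. After finitely many steps we reach a submanifold $C_{n+1}$ whose boundary tori are $\pi_1$-injective in $M-C_n$, by the loop theorem. These tori are among the original ones, so they miss $J$. This gives (3) and the unlinking condition. At least one torus remains, by the hypothesis on $C_0$.

We verify (2) by induction; it holds for $C_1$. Suppose an essential curve in $\bd C_{n+1}$, $n\geq1$, bounds a disk $D$ in $M-C_0$, transverse to $\bd C_n$. By (2) for $C_n$ all the curves of $D\cap\bd C_n$ are inessential. The capped root is then a disk in $M-C_n$ with the same boundary, which is impossible.
\end{proof}

Fix a toral quasi-exhaustion. For $n\geq2$ let
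\[ a_n=\inf\area(D\cap C_1), \]
where $D$ ranges over the properly embedded disks in $C_n$ with essential boundary. If there are no such disks, let $a_n=\infty$.

Given a disk cut into pieces as above, call a piece \textbf{accessible} if it can be reached from the root by crossing only essential curves. The accessible pieces form a rooted tree. Its leaves, the accessible pieces with no essential inner curve, will be called \textbf{terminal}.

\begin{lem}
Let $2\leq n<m$. Let $D$ be an embedded disk in $M$, transverse to $\bd C_n$, whose boundary is an essential curve in $\bd C_m$. Cut $D$ into pieces along $\bd C_n$.
\begin{enumerate}
\item The root is not terminal. Each terminal piece $Q$ lies in $C_n$ and has $\area(Q\cap C_1)\geq a_n$.
\item If there is only one terminal piece, then the capped root is an annulus, and $\bd D$ bounds a singular disk which has odd intersection number with some loop in $\bd C_n$.
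\end{enumerate}
\end{lem}

\begin{proof}
If the root were terminal, capping it would contract $\bd D$ in $M-C_0$, contrary to condition (2). So for a terminal piece $Q$ the surface $\widehat Q$ is a compressing disk for $\bd C_n$. By the same condition it meets $C_0$, and hence it lies in $C_n$. Since $\widehat Q\cap C_1=Q\cap C_1$, this proves (1).

If there is only one leaf, the accessible pieces form a chain $Q_0,\ldots,Q_k$. Here $Q_0$ is the root, $\widehat Q_0,\ldots,\widehat Q_{k-1}$ are annuli, and $\widehat Q_k$ is a disk. They lie alternately outside and inside $C_n$, beginning outside and ending inside, so $k$ is odd. Their union is a singular disk bounded by $\bd D$ which meets $\bd C_n$ in exactly $k$ disjoint essential curves. Some torus of $\bd C_n$ contains an odd number of these. They are parallel on that torus, and a loop in it crossing each of them once is the loop we want.
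\end{proof}

\begin{lem}
We have $0<a_2\leq a_3\leq\cdots$. If the quasi-exhaustion is unlinked, then $a_{n+1}\geq2a_n$ for all $n\geq2$.
\end{lem}

\begin{proof}
Choose a collar $\bd C_1\times[0,1]$ in $C_1-C_0$. Let $D$ be a proper disk in $C_2$ with essential boundary. For almost every $s$ it is transverse to $\bd C_1\times\{s\}$. It then meets this surface in an essential curve, since otherwise the capped root would miss $C_0$. The lengths of essential curves in these surfaces have a positive lower bound. The coarea formula now gives a positive lower bound for $\area(D\cap C_1)$ which does not depend on $D$.

Next let $D$ be a proper disk in $C_{n+1}$ with essential boundary. We may make it transverse to $\bd C_n$ without changing $D\cap C_1$. Lemma 4.2(1) gives $\area(D\cap C_1)\geq a_n$, and it gives $\area(D\cap C_1)\geq2a_n$ if there are two terminal pieces. In the unlinked case there are always two. Indeed, a non-zero multiple of any loop in $\bd C_n$ bounds a chain missing $\bd D$. So that loop has intersection number zero with every singular disk bounded by $\bd D$, and the situation of Lemma 4.2(2) cannot occur.
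\end{proof}

\section{Least area disks}

We quote two theorems.

\smallskip
\noindent\textbf{(A)} (Schoen and Yau \cite{SY}; see also \cite[section 8]{GL83}.) If a 3-manifold has a complete metric with $R>0$, then its fundamental group has no subgroup isomorphic to the fundamental group of a closed orientable surface of positive genus.

\smallskip
\noindent\textbf{(B)} (Meeks and Yau \cite{MY}.) Let $\Omega$ be a compact Riemannian 3-manifold with strictly convex boundary. A smooth simple closed curve in $\bd\Omega$ which is null-homotopic in $\Omega$ bounds a disk of least area, and this disk is smooth and properly embedded.

\smallskip
The next estimate is a standard one, by a method of Pogorelov; see \cite{Ca}.

\begin{lem}
Let $D$ be a stable minimal disk in a Riemannian 3-manifold, and let $B(\rho)$ be the intrinsic ball of radius $\rho$ about a point of $D$. If $B(L)$ misses $\bd D$ and $R\geq0$ on $B(L)$, then $\int_{B(L/2)}R\leq16\pi$.
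\end{lem}

\begin{proof}
Let $r$ be the intrinsic distance from the center, and let $\varphi=\max\{0,1-r/L\}$. Let $\kappa$ be the Gauss curvature of $D$. Stability and the Gauss equation give
\[ \tfrac12\int R\varphi^2\leq\int|\nabla\varphi|^2+\int\kappa\varphi^2 . \]
Let $\ell(\rho)$ be the length of $\bd B(\rho)$, and let $k(\rho)=\int_{B(\rho)}\kappa$. The inequality of Fiala and Hartman (\cite{Ha}; see also \cite{Ca}) states that
\[ \ell(\rho)\leq\int_0^\rho\bigl(2\pi\chi(B(s))-k(s)\bigr)\,ds \]
for almost every $\rho<L$. Since $\chi(B(s))\leq1$,
\[ \int\kappa\varphi^2=\frac2{L^2}\int_0^L\!\!\int_0^\rho k(s)\,ds\,d\rho\leq2\pi-\frac{2\area B(L)}{L^2}. \]
Also $\int|\nabla\varphi|^2=\area B(L)/L^2$. Thus $\int R\varphi^2\leq4\pi$, and $\varphi\geq\frac12$ on $B(L/2)$.
\end{proof}

\begin{lem}
Suppose $M$ is complete and $R>0$. Then for every toral quasi-exhaustion and every $n\geq2$ we have $a_n\leq16\pi/\min_{C_1}R$.
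\end{lem}

\begin{proof}
Fix $n$. Let $J$ be the closed 1-neighborhood of $C_n$, and let $\mu>0$ be the minimum of $R$ on the closed 1-neighborhood of $J$. By the monotonicity formula there is a $c>0$ such that, in any minimal surface, an intrinsic unit ball which is centered in $J$ and misses the boundary has area at least $c$. Choose $L$ with $(L-2)\mu c>64\pi$. Let $J'$ be the closed $(L+1)$-neighborhood of $J$. Choose $m>n$ so that the tori of $\bd C_m$ miss $J'$.

By (A) and the loop theorem $\bd C_m$ has a compressing disk in $M$. This disk meets $C_0$ and so lies in $C_m$. Let $\gamma$ be its boundary, and let $F$ be the torus containing $\gamma$. Take a compact submanifold whose interior contains $C_m\cup J'$, and remove from it a thin open collar on the outer side of $F$. Call the result $\Omega$. Change the metric near $\bd\Omega$, away from $J'$, to make the boundary strictly convex. By (B), $\gamma$ bounds an embedded least area disk $D$ in $\Omega$.

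Move $\bd C_n$ by a small isotopy, supported in $J-C_1$, so that it is transverse to $D$. This does not change $a_n$. By Lemma 4.2 the disk $D$ has a terminal piece $Q\subseteq J$ with $\area(Q\cap C_1)\geq a_n$. Fix $x\in Q$. The intrinsic ball $B(L)$ about $x$ lies in $J'$, so Lemma 5.1 applies to it, with the original metric.

We claim that $Q\subseteq B(L/2)$. If not, then since $Q$ is connected it contains a point at intrinsic distance $2i$ from $x$ for each integer $i$ with $0\leq2i\leq L/2-1$. There are at least $(L-2)/4$ of these points. The open intrinsic unit balls about them are disjoint and lie in $B(L/2)$, and each contributes at least $\mu c$ to the integral of $R$. The total exceeds $16\pi$, contrary to Lemma 5.1. This proves the claim, and hence
\[ a_n\min_{C_1}R\leq\int_{Q\cap C_1}R\leq16\pi. \qedhere \]
\end{proof}

\section{The proofs of Theorems 1 and 2}

\begin{proof}[Proof of Theorem 2]
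We saw in the introduction that $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)$ is trivial.

Assume (1). By a theorem of Kazdan \cite{Ka}, a manifold with a complete metric which has $R\geq0$ and is not Ricci flat also has a complete metric with $R>0$. In dimension three a Ricci flat metric is flat. An open flat 3-manifold is a vector bundle over a point, a circle, a torus, or a Klein bottle, and only \RRR\ has $b_1=0$. Since \RRR\ satisfies (3), we may assume that $R>0$.

Suppose some compact set does not lie in the interior of a compact submanifold bounded by spheres. Enlarge it to a compact, connected submanifold $C_0$. Theorem 3 and Lemma 4.1 give an unlinked toral quasi-exhaustion at $C_0$. By Lemma 4.3 we have $a_n\geq2^{n-2}a_2$ with $a_2>0$. This contradicts Lemma 5.2.

So $M$ is exhausted by compact submanifolds bounded by spheres. Cut $M$ along all these spheres, and cut each resulting compact component along the spheres of its prime decomposition. We obtain a locally finite family of spheres whose capped complementary components are closed and prime. Each of them has $b_1=0$, and so is irreducible, and its fundamental group injects into $\pi_1(M)$. By geometrization and the theorem of Kahn and Markovic \cite{KM}, an infinite fundamental group of a closed irreducible 3-manifold contains the group of a closed orientable surface of positive genus. So by (A) all these groups are finite. By geometrization the components are spherical space forms.
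\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorem 2 each compact subset of $M$ lies in a compact, connected submanifold $K$ bounded by spheres. A contractible 3-manifold is irreducible, by the Poincar\'e conjecture, so each of these spheres bounds a ball. Since $M$ is not compact, one of the balls contains $K$. Thus $M$ is an ascending union of open 3-cells, and it is homeomorphic to \RRR\ by Brown's theorem \cite{Br}. Homeomorphic smooth 3-manifolds are diffeomorphic.
\end{proof}

\section{The infinite cyclic case}

\begin{proof}[Proof of Theorem 4]
If every compact subset of $M$ lies in a ball, then $M$ is \RRR\ as above. So let $C_0$ be a compact, connected submanifold which lies in no ball.

Given a compact set containing $C_0$, enclose it in a submanifold $K$ as in Theorem 3, and add to $K$ all compact components of $M-\inte K$. Let $F$ be a component of $\bd K$. Any compact submanifold with boundary $F$ now contains $K$. So $F$ does not lie in a ball. In particular it is not a sphere. It is therefore a torus, and it is compressible by (A). A compressible torus in an irreducible 3-manifold either lies in a ball or bounds a solid torus. Hence $K$ lies in a solid torus.

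Thus $M$ has an exhaustion by solid tori $C_1,C_2,\ldots$ with $C_0\subseteq\inte C_1$. Compressing $\bd C_n$ in $M-C_0$, on either side, would give a compact submanifold which contains $C_0$ and is bounded by one sphere. This would be a ball. So $\{C_n\}$ is a toral quasi-exhaustion at $C_0$.

By Lemmas 4.3 and 5.2 the sequence $a_n$ is positive, nondecreasing, and bounded. So $a_{n+1}<2a_n$ for all large $n$. For such $n$, Lemma 4.2(1) shows that some meridian disk of $C_{n+1}$ has exactly one terminal piece. Its capped root is an annulus in $C_{n+1}-\inte C_n$ running from a meridian of $C_{n+1}$ to an essential curve in $\bd C_n$. That curve is equal to or disjoint from the boundary of the capped terminal piece, so it is a meridian of $C_n$. Adding a meridian disk of $C_n$ gives the disk required in (2), once finitely many terms have been discarded.

Each remaining inclusion $C_n\subseteq C_{n+1}$ induces an isomorphism of fundamental groups, so $\pi_1(M)$ is infinite cyclic. The annuli can be isotoped to match along the tori. Together with one meridian disk they form a proper plane which meets a core circle exactly once. This plane does not separate $M$, so it bounds no halfspace.
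\end{proof}

\end{document}
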